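# The sharp regularity threshold in the central limit theorem for β-ensembles, up to the spectral edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** Johansson conjectured in 1998 that the central limit theorem for linear eigenvalue statistics holds whenever the limiting variance is finite, that is, on $H^{1/2}$. For analytic one-cut β-ensembles we prove that this is true if and only if $\beta<4$. We determine the exact Sobolev threshold for every β; for $\beta>4$ it is $1-2/\beta$. Test functions need not vanish at the spectral edges. For $\beta<4$ we also extend the Basor–Widom central limit theorem to the Airy$_\beta$ process and to $H^{1/2}$ test functions.

## 1. Introduction

Let $\lambda_1,\dots,\lambda_N$ have density proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\, e^{-\frac{\beta N}{2}\sum_j V(\lambda_j)},$$
and put $\mathcal N(f)=\sum_j f(\lambda_j)$. We assume that $V$ is analytic and one-cut regular, in the sense of (A1)–(A4) of [BMP]. In particular, the equilibrium measure $\mu_V$ lives on an interval $[A,B]$ and has square-root edges. The case $V=x^2/2$ is the Gaussian β-ensemble (GβE). For real $f$ write
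$$f\Big(\tfrac{A+B}2+\tfrac{B-A}2\cos\phi\Big)=\sum_{k\ge0}c_k\cos k\phi,\qquad \sigma^2(f)=\frac1{2\beta}\sum_k kc_k^2 .$$
For smooth $f$, the variable $\mathcal N(f)-N\int f\,d\mu_V$ is asymptotically Gaussian with variance $\sigma^2(f)$, and with mean zero if $\beta=2$ [J, BG, BLS].

Basor and Widom [BW] proved the analogue at the edge, for $\beta=2$ and Schwartz functions, and remarked that they "could get by with much less". Johansson [J, Remark 2.5] conjectured that $\sigma^2(f)<\infty$ suffices. This condition says that $f|_{[A,B]}$ is the restriction of a function in $H^{1/2}(\mathbb R)$. Some control beyond the edges is necessary, as $f=1_{(B,\infty)}$ shows, so we work in $H^s(\mathbb R)$.

### Previous results

On the line, the conjecture was known for the GUE (Kopel [K]). Landon and Sosoe [LS] reached $H^{1/2+\varepsilon}$ for the GOE and smooth Wigner matrices, with $f$ supported in the bulk. For general β and $V$, the results of [J, BG, BLS] require several derivatives. For the circular ensemble and Sine$_\beta$, Gorbunov [G] reached $H^{1/2}$ when $\beta\le2$; see also [JM].

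Building on Qu and Valkó [QV], Assiotis [A] proved that for $\beta>2$ the truncated pair correlation of Sine$_\beta$ decays like $r^{-4/\beta}\cos2\pi r$. At the edge, Gorin and Zhang [GZ] proved a Gaussian free field limit for the Airy$_\beta$ height function, tested against a class of signed measures.

### New results

Call $s\ge\frac12$ **admissible** if
$$s\ge\tfrac12\quad(\beta<4),\qquad s>\tfrac12\quad(\beta=4),\qquad s\ge1-\tfrac2\beta\quad(\beta>4).$$

**Theorem A.** Let $\beta>0$ and $s\ge\frac12$.

1. If $s$ is admissible, then for every real $f\in H^s(\mathbb R)$ there are constants $d_N$ such that $\mathcal N(f)-d_N$ converges in law to a centred Gaussian of variance $\sigma^2(f)$. One can take $d_N$ to be the median. For the GβE one can take the mean, and for $\beta=2$ one can take $N\int f\,d\mu_V$.
2. If $s$ is not admissible, there is a real $f\in H^s(\mathbb R)$, supported in $(A,B)$, such that $\mathcal N(f)-d_N$ is not tight for any constants $d_N$. For $\beta>4$, $f$ can also be taken in the Hölder class $C^s$.

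Put $[f]^2=\iint|f(x)-f(y)|^2(x-y)^{-2}dx\,dy$.

**Theorem B.** For the GβE and admissible $s$, $\operatorname{Var}\mathcal N(f)\le C_{\beta,s}\|f\|_{H^s}^2$ for all $N$ and $f$. If $\beta<4$, the scale-invariant bound $\operatorname{Var}\mathcal N(f)\le C_\beta[f]^2$ holds.

**Theorem C.** Let $\beta<4$ and let $f\in H^{1/2}(\mathbb R)$ be real.

1. Let $|E_N|\le2$ and $0<\varepsilon_N\le1$, with $N\varepsilon_N(2-|E_N|+\varepsilon_N)^{1/2}\to\infty$. Put $f_N=f((\cdot-E_N)/\varepsilon_N)$. Then, for the GβE and all real $t$,
$$\mathbb E e^{it(\mathcal N(f_N)-\mathbb E\mathcal N(f_N))}-e^{-t^2\sigma^2(f_N)/2}\to0.$$
2. Let $(\mathfrak a_j)$ be the Airy$_\beta$ process and let $f$ have compact support. As $L\to\infty$, the centred sum $\sum_j f(\mathfrak a_j/L)$ converges in law to a Gaussian of variance
$$\frac2\beta\int_0^\infty x\Big(\frac1{2\pi}\int e^{ixy}f(-y^2)\,dy\Big)^2dx .$$

**A conflicting claim.** The preprint [Z] states the CLT for the GβE, for all $\beta>0$ and all bulk-supported $f\in H^{1/2+\varepsilon}$. For $\beta\le4$ this is contained in Theorem A(1). For $\beta>4$ it is incompatible with Theorem A(2). The covariance lemma in §2.2 of the cited version uses a decay $e^{-cN\beta T}$ for the Dyson semigroup. In that normalization, however, $\sum_j\lambda_j$ is an eigenfunction that decays only like $e^{-T/2}$.

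### Method

We attach independent Gamma weights to the particles, as in the spectral measure of the tridiagonal model [DE]. The joint law of the weighted Stieltjes transform at two points satisfies an exact, closed differential equation at finite $N$ (§3). Its derivation is modelled on the correspondence between the BPZ and Knizhnik–Zamolodchikov equations [RT].

In a suitable coordinate the equation becomes a hierarchy like that of [QV]. We treat it by a normal form, as [A] does for Sine$_\beta$, but uniformly up to the edge (§5). The oscillating part of the correlations decays with exponent $4/\beta$, and so is summable exactly when $\beta<4$.

## 2. Notation and a priori bounds

Until §7 we consider the GβE, and $\mu$ is the semicircle law. Put $\kappa=2/\beta$. Implicit constants never depend on $N$. For $z=x+i\eta$ let
$$b=\sqrt{z^2-4}\sim z,\qquad m=\tfrac{z-b}2,\qquad \tilde m=\tfrac{z+b}2=\tfrac1m,$$
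$$S=\frac1N\sum_j\frac1{z-\lambda_j},\qquad X=N(S-m).$$
We use two results of Bourgade, Mody and Pain [BMP, Theorem 1.1, Remark 1.3, Corollary 1.6]. There is $\eta_0>0$ such that, for every $p$,
$$\|X(z)\|_p\lesssim1/\eta\qquad(0<\eta\le\eta_0,\ |x|\le2+\eta),\tag{2.1}$$
$$\mathbb P\big(\max_j|\lambda_j|>2+kN^{-2/3}\big)\lesssim k^{-p}\qquad(k\ge1).\tag{2.2}$$
For $k>N^{2/3}$, (2.2) follows from Gaussian concentration. For bounded $N$, (2.1) is trivial for all η.

Let $\xi_j$ be i.i.d. Gamma variables, independent of λ, with $\mathbb Ee^{-t\xi_j}=(1+\kappa t)^{-1/\kappa}$. Define
$$M=\frac1N\sum_j\frac{\xi_j}{z-\lambda_j},\qquad w=\frac{M-m}{M-\tilde m},\qquad Y=\frac w{1-w}=-\frac{M-m}b .$$
Then $\mathbb E[M\mid\lambda]=S$.

Fix a small $\delta>0$ and put
$$D=\{0<\eta<\delta(2-|x|)\},\qquad D'=\{0<\eta<3\delta(2-|x|)\},$$
$$q=\sqrt{4-x^2},\qquad h=N\eta q,\qquad n=Nq^3 .$$
So $h$ is the height in units of the particle spacing, and $n$ is comparable to the number of particles between $x$ and the nearer edge. In $D'$ we have $b=iq(1+O(\delta))$ and $\operatorname{Im}\tilde m\asymp-\operatorname{Im}m\asymp q$. For $x\ge-1$ we have $|m-1|+|\tilde m-1|\lesssim q$, and for $x\ge0$ we have $0\le\operatorname{Re}b\lesssim\eta/q$.

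Let $\Theta=\{0\}\cup\{e^{-u}:|\operatorname{Im}u|\le\operatorname{Re}u\}$. This is a multiplicative semigroup containing $[0,1]$.

**Lemma 2.1.** In $D'$, for all $\theta\in\Theta$,
$$\|Y\|_p\lesssim h^{-1/2}+h^{-1},\qquad |w|\le1+C\eta/q^2,\qquad |1-\theta w|\gtrsim|1-w|.$$

*Proof.* The Marcinkiewicz–Zygmund inequality gives $\|M-S\|_p\lesssim\|(|\operatorname{Im}S|/N\eta)^{1/2}\|_p$. With (2.1) this gives the first bound.

Since $\operatorname{Im}M<0$, we have $|M-m|\le|M-\tilde m|+|\overline{\tilde m}-m|$. This gives the second bound.

For the third, write
$$\frac{1-\theta w}{1-w}=-\frac{1-\theta}b\Big(M-\frac z2-\frac b2\coth\frac u2\Big).$$
As $|\arg\coth(u/2)|\le\pi/4$, the bracket has imaginary part at most $-c|b\coth(u/2)|$. So the modulus of the ratio is $\gtrsim|1+\theta|\gtrsim1$. ∎

**Boxes.** Let $\Sigma=\{z\in D':x\ge0,\ h\le1\}$. For $i\ge1$ put
$$I_i=\{x\in[0,2]:i-1\le N(2-x)^{3/2}<i\},\qquad \ell_i=N^{-2/3}i^{-1/3}.$$
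Choose $x_i\in I_i$, and let $B_i$ be the part of Σ above $I_i$. Then $|I_i|\le\ell_i$. For $i\ge2$ we have $n\asymp i$ and $\ell_i\asymp1/(Nq)$ on $B_i$. Below, $K_0\ll K$ are large constants.

**Integration by parts.** Write the density as $e^{-\mathcal H}$ and put $\nabla^*v=v\cdot\nabla\mathcal H-\operatorname{div}v$. Then $\mathbb E\nabla^*v=0$ for smooth vector fields of polynomial growth that are tangent to the hyperplanes $\lambda_i=\lambda_j$. Applying this twice gives Bochner's identity
$$\mathbb E[\nabla^*v\,\nabla^*v']=\mathbb E\Big[\frac{\beta N}2\sum_jv_jv_j'+\frac\beta2\sum_{i\ne j}\frac{(v_i-v_j)(v_i'-v_j')}{(\lambda_i-\lambda_j)^2}+\sum_{i,j}\partial_iv_j\,\partial_jv_i'\Big].\tag{2.3}$$

## 3. An exact identity

**Proposition 3.1.** Let $z_1\ne z_2$ be non-real, $d=z_1-z_2$ and $M_a=M(z_a)$. Let $\Phi(M_1,M_2)$ be a product of two rational functions, each without poles in the closed half-plane containing its argument. Put $v_j=\mathbb E[\xi_j\Phi\mid\lambda]/(z_1-\lambda_j)$. Then
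$$\mathbb E\Big[\big(M'(z_1)+N(M_1^2-z_1M_1+1)\big)\Phi+\kappa M_1\partial_1\Phi+\kappa\Big(M_2+\frac{(M_1-M_2)^2}d\Big)\partial_2\Phi\,\Big|\,\lambda\Big]=-\frac\kappa N\nabla^*v.\tag{3.1}$$
If Φ depends only on $M_1$, then for $i\ne j$
$$\frac{v_i-v_j}{\lambda_i-\lambda_j}=\frac{\mathbb E[\xi_i\xi_j\Phi\mid\lambda]}{(z_1-\lambda_i)(z_1-\lambda_j)}.\tag{3.2}$$

*Proof.* By partial fractions, Laplace transforms and differentiation at $p_a=0$, it suffices to treat $\Phi=e^{-Np_1M_1-Np_2M_2}$ with $p_a\in i\,\mathrm{sgn}(\operatorname{Im}z_a)[0,\infty)$. Put
$$J(\lambda)=1+\kappa\sum_a\frac{p_a}{z_a-\lambda},\qquad e_a(\lambda)=\frac1{(z_a-\lambda)J(\lambda)},\qquad e=e_1-e_2 .$$
Then $\operatorname{Re}J\ge1$ and $\Xi:=\mathbb E[\Phi\mid\lambda]=\prod_jJ(\lambda_j)^{-1/\kappa}$.

Under $\langle\cdot\rangle=\mathbb E[\,\cdot\,\Phi\mid\lambda]/\Xi$, the $\xi_j$ are independent with mean $1/J(\lambda_j)$ and variance $\kappa/J(\lambda_j)^2$. So $v_j=\Xi e_1(\lambda_j)$ and, with sums over particles, $N\langle M_a\rangle=\sum e_a$ and
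$$N^2\langle M_1^2\rangle=\Big(\sum e_1\Big)^2+\kappa\sum e_1^2,\qquad N^2\langle(M_1-M_2)^2\rangle=\Big(\sum e\Big)^2+\kappa\sum e^2 .$$
From $1/e_1=z_1-\lambda+\kappa p_1+\kappa p_2+\kappa p_2d/(z_2-\lambda)$ we get
$$\frac{e_1(\lambda)-e_1(\lambda')}{\lambda-\lambda'}=e_1(\lambda)e_1(\lambda')-\frac{\kappa p_2}d\,e(\lambda)e(\lambda'),$$
$$\lambda e_1=z_1e_1-1+\kappa p_1e_1+\kappa p_2e_2 .$$
The first formula with $p_2=0$ gives (3.2). By definition of $\nabla^*$,
$$-\frac{\kappa\nabla^*v}\Xi=\sum_{i,j}\frac{e_1(\lambda_i)-e_1(\lambda_j)}{\lambda_i-\lambda_j}+\kappa\sum e_1'-\sum\frac{(e_1J)'}J-N\sum\lambda e_1,$$
where the terms $i=j$ mean $e_1'(\lambda_j)$. The first two sums together equal $N^2\langle M_1^2-\kappa p_2(M_1-M_2)^2/d\rangle$. The third term equals $N\langle M'(z_1)\rangle$. The last equals $N^2\langle1-z_1M_1-\kappa p_1M_1-\kappa p_2M_2\rangle$. Now use $\partial_a\Phi=-Np_a\Phi$. ∎

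Take expectations in (3.1) with $\Phi=\partial_1\varphi$. This gives the closed equation
$$\partial_{z_1}\mathbb E\varphi(M_1,M_2)=-\mathbb E\Big[N(M_1^2-z_1M_1+1)\partial_1\varphi+\kappa M_1\partial_1^2\varphi+\frac{\kappa Q(M_1,M_2)}d\,\partial_1\partial_2\varphi\Big],\tag{3.3}$$
where $Q(M_1,M_2)=dM_2+(M_1-M_2)^2$.

## 4. Regularity on the microscopic scale

**Lemma 4.1.**

(a) On $\{|x-x_i|\le2\ell_i\}$ the intensity of the particles is $O(1/\ell_i)$, and the number of particles is bounded in every $L^p$. On $2+N^{-2/3}[k-1,k]$ the same holds with $\ell_1$ in place of $\ell_i$ and an extra factor $k^C$.

(b) If $j\ge K$ and $i\ge j+K$, then for all $a,a'\ge0$ the function $(\ell_i\partial_z)^a(\ell_j\bar\partial_\zeta)^{a'}\,\mathbb E[Y(z)\overline{Y(\zeta)}]$ is $O_{a,a'}(1)$ on $B_i\times B_j$.

*Proof.* Write $\ell=\ell_i$, $u=x_i+i\ell$ and $P(\lambda)=\ell^2/|u-\lambda|^2$. By (2.1), $\mathcal N(P)$ and $N\ell(S(u)-u/2)$ are bounded in every $L^p$.

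Take a smooth bump χ at scale ℓ, equal to 1 for $|\lambda-x_i|\le2\ell$ and to 0 for $|\lambda-x_i|\ge3\ell$. Put $\mathcal D=\ell\sum_k\chi(\lambda_k)\partial_k$. Then $\mathbb E[\mathcal DH]=\mathbb E[\Omega H]$, where
$$\Omega=-\beta\sum_k\chi(\lambda_k)N\ell\big(S(u)-\tfrac{\lambda_k}2\big)-\frac\beta2\sum_{k,l}\psi(\lambda_k,\lambda_l)+\big(\tfrac\beta2-1\big)\ell\,\mathcal N(\chi'),$$
$$\psi(\lambda,\lambda')=\ell\Big(\frac{\chi(\lambda)-\chi(\lambda')}{\lambda-\lambda'}-\frac{\chi(\lambda)}{u-\lambda'}-\frac{\chi(\lambda')}{u-\lambda}\Big).$$
We have $|\psi|\lesssim P(\lambda)P(\lambda')$, and each derivative gains a factor $|u-\lambda|^{-1}$ or $|u-\lambda'|^{-1}$. Since $N\ell^2\le1$, Ω is bounded in every $L^p$.

(a) The number of particles is $\lesssim\mathcal N(P)$. For φ supported in the interval, $\ell\,\mathbb E\mathcal N(\varphi')=\mathbb E[\Omega\mathcal N(\varphi)]=O(\|\varphi\|_\infty)$. So there the intensity has total variation $O(1/\ell)$ and integral $O(1)$, which gives the bound. Beyond the edge, compare $P$ and $S(u)$ with their versions at $2+i\ell_1$. This costs a power of $k$.

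(b) Let $\mathcal D',\Omega',\chi',\ell'$ now denote the same objects for box $j$. Call a random function of $(z,\zeta)$ *regular* if every composition of $\ell\partial_z,\ \ell'\bar\partial_\zeta,\ \mathcal D,\ \mathcal D'$ maps it to a function bounded in every $L^p$. Regular functions form an algebra. The boxes are at distance at least $10(\ell+\ell')$, so Ω and Ω′ are regular.

Let $y=N\ell(M(z)-m(u))$, and define $y'$ likewise at $\bar\zeta$. The functions
$$(\ell\partial_z+\mathcal D)y=\ell^2\sum_k\frac{\xi_k(\chi(\lambda_k)-1)}{(z-\lambda_k)^2},\qquad\mathcal D'y=\ell\ell'\sum_k\frac{\xi_k\chi'(\lambda_k)}{(z-\lambda_k)^2}$$
are regular, and so are their counterparts for $y'$.

Let $\mathcal M$ be the module over the regular functions spanned by $1,y,y',yy'$. It contains $Y(z)\overline{Y(\zeta)}$. For $H\in\mathcal M$,
$$\ell\partial_z\mathbb EH=\mathbb E[(\ell\partial_z+\mathcal D-\Omega)H],$$
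and the new integrand lies in $\mathcal M$. The same holds in ζ. By Lemma 2.1, every derivative in (b) is therefore $O(1/(h(z)h(\zeta)))$. Integrating twice downwards in each variable from height $h=1$ removes this factor. ∎

## 5. Decay of correlations

### The hierarchy

Fix $z_1,\zeta\in\Sigma$ and put $z_2=\bar\zeta$. In this section $x_2,q_2,h_2,n_2$ refer to ζ, while $b_2,m_2,w_2$ are evaluated at $z_2$. Assume
$$n_2\ge K_0,\qquad x_2-\operatorname{Re}z_1\ge t_0:=1/(\delta Nq_2).$$
Let $z=x_2-t+i\eta_1$ move left from $t=t_0$ until it reaches $z_1$. This path lies in Σ, and on it $\eta/q^2\lesssim n_1^{-1/3}$. So $|w|^k\lesssim1$ for $k\lesssim n_1^{1/3}$, and we use only such $k$. Put
$$R=Ntq_2^{3/2}q^{-1/2},\qquad A=\frac q{q_2t},\qquad\rho=\frac A{Nq}.$$
Then $R\asymp1$ at the start. For $0<\alpha<\frac23$,
$$\frac{dR}R\asymp\frac{dt}t,\quad R\lesssim n,\quad\rho\le\frac1R,\quad tA\rho\lesssim R^{-2/3},\quad\rho\,n_2^{-\alpha}\lesssim R^{-2\alpha}.\tag{5.1}$$
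To check this, use $q^2-q_2^2=t(x+x_2)$ and $t\le q^2$. If $q\le2q_2$, then $R\asymp1/\rho\lesssim n_2$. If $q>2q_2$, then $t\asymp q^2$, $R\asymp(nn_2)^{1/2}$ and $\rho\asymp n^{-2/3}n_2^{-1/3}$.

Let $\mathcal G$ be the class of rational functions with all poles in $\{1/\theta:\theta\in\Theta\}$. For $G\in\mathcal G$ put
$$u_k[G](z)=\mathbb E[w(z)^kG(w_2)],\qquad\|G\|_l=\max_{j\le l}\,\sup_{\theta\in\Theta}\mathbb E|G^{(j)}(\theta w_2)| .$$

**Lemma 5.1.** For $k\ge1$,
$$u_k[G]'=a_ku_k[G]+k\gamma\,u_k[wG']+\sum_{j\ge0,\ 0<|j-k|\le2}u_j[\mathcal A_{kj}G],\tag{5.2}$$
where
$$a_k=kNb+\frac{(\kappa-1)k}b-\frac{3\kappa k^2z}{b^2},\qquad\gamma=\frac{2\kappa b_2}{b\,(z-z_2)}.$$
Each $\mathcal A_{kj}$ is a combination of $1,\partial_w,w\partial_w,w^2\partial_w$. Its coefficients, as well as $a_k-kNb$ and γ, are $O(k^2A)$ and have $z$-derivatives $O(k^2A^2)$. The coefficient of $1$ obeys these bounds with $q^{-2}$ in place of $A$. The coefficient of $\partial_w$ in $\mathcal A_{10}$ is $-Nb\,\mathcal K(z,\zeta)$, where
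$$\mathcal K(z,\zeta)=\frac{\kappa\,mm_2}{Nbb_2(1-mm_2)} .$$

*Proof.* We change variables in (3.3). We have
$$\partial_M=-\frac{(1-w)^2}b\,\partial_w,\qquad(M^2-zM+1)\partial_M=-bw\partial_w,$$
and at fixed $M$ we have $\partial_zw=-(1-w)(m+\tilde mw)/b^2$. Next,
$$M\partial_M^2w^k=\frac k{b^2}(m-zw+\tilde mw^2)\big((k-1)w^{k-2}-2kw^{k-1}+(k+1)w^k\big).$$
The coefficient of $w^k$ here is $k(3kz-b)/b^2$. These formulas give $a_k$ and the coefficients of $1$.

For the mixed term,
$$(1-w)^2Q(M,M_2)=Q(m,M_2)-2w(M_2^2-z_2M_2+1)+w^2Q(\tilde m,M_2).$$
The middle term gives γ. The other two, multiplied by $(1-w_2)^2$, are quadratics in $w_2$ with coefficients $O(q^2)$. Finally, $Q(m,m_2)=-b(m-m_2)$ and
$$d=-\frac{(m-m_2)(1-mm_2)}{mm_2}.\tag{5.3}$$
These two formulas give $\mathcal K$. ∎

The term $u_0[G]$ does not depend on $z$. Define the non-oscillating part of $u_k$ by
$$u_k^0[G]=-\frac{u_0[\mathcal A_{k0}G]}{kNb}.$$
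It is $O(\rho\|G\|_1)$ and vanishes for $k>2$.

**Lemma 5.2.** Let $0<\alpha\le\kappa$ with $\alpha<\frac23$. There are constants $C,c>0$ such that the following hold along the path, for $k\ge1$.

(a) $|\mathbb Ew^k|\lesssim k^Cn^{-\alpha}$. This part does not involve ζ and needs only $n\ge K_0$.

(b) If $G(0)=0$, then $|u_k[G]-u_k^0[G]|\lesssim k^C\|G\|_CR^{-2\alpha}$.

(c) Let $\kappa<\frac12$ and $G(0)=0$. If $k\ge2$, or if $G'(0)=0$ and $q_1\lesssim q_2$, then $|u_k[G]|\lesssim k^C\|G\|_CR^{-2\kappa-c}$.

(d) Let $\kappa<\frac12$ and $\mathcal E=\exp\int(a_1+\gamma)$, integrated from the start of the path. Then $|\mathcal E|\asymp R^{-2\kappa}$, and $u_1[w]=\mathsf B\,\mathcal E+O(R^{-2\kappa-c})$ with $\mathsf B$ independent of $z$.

*Proof.* **Damping.** Let $z_*$ lie to the left of $z$. We have $\operatorname{Re}(Nb+(\kappa-1)/b)\ge0$, and $|b|$ increases to the left. Hence
$$\Big|\exp\int_z^{z_*}a_k\Big|\le\Big|\frac{b(z)}{b(z_*)}\Big|^{3\kappa k^2}\le1 .$$
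Also $\gamma=\frac{2\kappa q_2}{qt}(1+O(\delta))$, so $\theta(z):=\exp\int_z^{z_*}\gamma$ lies in Θ.

By (5.3), a primitive of γ is $2\kappa\log\frac{m-m_2}{1-mm_2}$, and this fraction has modulus $\asymp q^2/t$. Therefore
$$\Pi(z):=\Big|\frac{b(z)}{b(z_*)}\Big|^{3\kappa}|\theta(z)|\asymp\Big(\frac{R(z)}{R(z_*)}\Big)^{2\kappa},\qquad\Pi\le1.\tag{5.4}$$

**(a)** Take $G=1$, and start the path at the point where $n=K_0$. By (5.2), the function
$$y=u_k[1]+\sum_j\frac{u_j[\mathcal A_{kj}1]}{(k-j)Nb}$$
satisfies $y'=a_ky+O(k^C/(nq^2))$ and $y=\mathbb Ew^k+O(k^C/n)$. The propagator is $\lesssim(n(z)/n(z_*))^\kappa$. Duhamel's formula, summed over dyadic values of $n$, gives (a).

**(b)** Put $\hat u_k=u_k-u_k^0$ for $k\ge1$. These functions satisfy (5.2), with the term $j=0$ replaced by a source $\varrho_k[G]$. The source and its $z$-derivative are bounded by $k^C\|G\|_C$ times $A\rho$ and $A^2\rho$ respectively. Set
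$$\tilde u_k[G]=\hat u_k[G]+\sum_{j\ge1,\ j\ne k}\frac{\hat u_j[\mathcal A_{kj}G]}{(k-j)Nb}+\frac{\varrho_k[G]}{kNb}.$$
Let $H(\vartheta)$ be the statement that $|\hat u_k[G]|\lesssim k^C\|G\|_CR^{-\vartheta}$ for all $G\in\mathcal G$. Clearly $H(0)$ holds.

Assume $H(\vartheta)$ with $\vartheta\le1$. When we differentiate $\tilde u_k$, the off-diagonal terms and the source cancel. Every remaining error is $O(k^CA\rho)$ times either $\rho\|G\|_C$ or some $\hat u_j[w^iG^{(l)}]$ with $i,l$ bounded. By (5.1),
$$\tilde u_k[G]'=a_k\tilde u_k[G]+k\gamma\,\tilde u_k[wG']+O\big(k^C\|G\|_C\,t^{-1}R^{-2/3-\vartheta}\big),\tag{5.5}$$
and $|\tilde u_k[G]-\hat u_k[G]|\lesssim k^C\|G\|_CR^{-1-\vartheta}$.

Apply (5.5) to the moving test function $G_z=G(\theta(z)^k\,\cdot\,)$. Its $z$-derivative cancels the term containing γ. If $G$ vanishes at 0 to order $\nu\in\{1,2\}$, then $\|G_z\|_C\lesssim|\theta(z)|^{k\nu}\|G\|_C$. For $G(0)=0$, Duhamel's formula and (5.4) give
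$$|\hat u_k[G]|\lesssim k^C\|G\|_C\Big(R^{-2\kappa}+R^{-1-\vartheta}+\int_1^R\Big(\frac{R'}R\Big)^{2\kappa}R'^{-2/3-\vartheta}\frac{dR'}{R'}\Big).\tag{5.6}$$
With $\vartheta=0$ the bracket is $O(R^{-\alpha})$. Constant $G$ are covered by (a), because $R\lesssim n$. So $H(\alpha)$ holds. With $\vartheta=\alpha$ the bracket is $O(R^{-2\alpha})$, which proves (b).

**(c)** In both cases the total damping factor is $\lesssim\Pi^2$. So (5.6) holds with $4\kappa$ in place of $2\kappa$ and with $\vartheta=\kappa$. Also $u_k^0=O(\|G\|_1/R)$.

**(d)** Along the path, $\int N\operatorname{Re}b\,dx\lesssim h_1\le1$. With (5.4) this gives $|\mathcal E|\asymp R^{-2\kappa}$. By (5.5) with $\vartheta=\kappa$, we have $(\tilde u_1[w]/\mathcal E)'=O(t^{-1}R^{\kappa-2/3})$. Let $\mathsf B$ be the value of $\tilde u_1[w]/\mathcal E$ at $z_1$, and use $u_1[w]-\tilde u_1[w]=O(1/R)$. ∎

### Summing the modes

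For $\tau\in[0,1]$ let $F_\tau(w)=w/(1-\tau w)$. Thus $F_1(w)=Y$, and $|F_\tau(w)|\lesssim|Y|$ by Lemma 2.1. Let $R_{ij}=i-j$ if $j<i\le4j$, and $R_{ij}=\sqrt{ij}$ if $i>4j$.

**Proposition 5.3.** Let $j\ge K$, $i\ge j+K$, $z\in B_i$ and $\zeta\in B_j$. Assume that $\tau=1$, or that $h(z),h(\zeta)\ge\frac12$. Then, for every $\alpha<\min(\kappa,\frac23)$,
$$\big|\mathbb E\big[F_\tau(w(z))\overline{F_\tau(w(\zeta))}\big]-\mathcal K(z,\zeta)\big|\lesssim R_{ij}^{-2\alpha}.$$
If $\kappa<\frac12$ and $i\le4j$, one can take $\alpha=\kappa$.

*Proof.* Take $z_1=z$, so that $R\asymp R_{ij}$. By Lemmas 2.1 and 4.1(b) we may assume that $R$ is large.

*Truncation.* Let $F_\tau^L=\sum_{k\ge1}\chi(k/L)\tau^{k-1}w^k$, where χ is smooth, equals 1 on $[0,1]$ and vanishes on $[2,\infty)$. Summation by parts shows that $(1-\tau w)^{r+1}(F_\tau-F_\tau^L)$ is a polynomial of degree $O(L)$ with coefficients $O(L^{-r-1})$. Since $(1-w)^{-1}=1+Y$, Lemma 2.1 gives, for $L\lesssim n^{1/3}$ and every $r$,
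$$\|F_\tau(w)-F_\tau^L(w)\|_p\lesssim(Lh)^{-r}h^{-1}.\tag{5.7}$$

*Means.* Fix $\alpha<\alpha'<\min(\kappa,\frac23)$. We claim that
$$|\mathbb EF_\tau(w_2)|+|\mathbb EF_\tau(w_2)^2|\lesssim h_2^{-C}n_2^{-\alpha'}.$$
If $h_2\le n_2^{-1/4}$, this follows from Lemma 2.1. Otherwise use Lemma 5.2(a), with an exponent slightly larger than $\alpha'$, and (5.7) with $L=n_2^{\varepsilon'}/h_2$ for a small $\varepsilon'$.

The functions $F_\tau'-1$, $wF_\tau'$ and $w^2F_\tau'$ are bounded linear combinations of $F_\tau$ and $F_\tau^2$. By Lemma 5.1 and (5.1),
$$u_k^0[F_\tau]=1_{k=1}\mathcal K+O(h_2^{-C}R^{-2\alpha'}).$$

*Heights at least $R^{-\varepsilon}$.* Suppose $h(z),h(\zeta)\ge R^{-\varepsilon}$. Truncate the first factor at $L=R^{2\varepsilon}$ and apply Lemma 5.2(b), noting that $\|F_\tau\|_C\lesssim h_2^{-C-1}$. The total error is $O(R^{C\varepsilon-2\alpha'})$, which suffices for small ε.

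For the endpoint $\alpha=\kappa$, part (b) bounds the term $u_1[w]$ by $O(R^{-2\kappa})$ with no loss. Part (c) bounds the sum of all other terms by $O(R^{C\varepsilon-2\kappa-c})$, and $\mathcal K=O(1/R)$.

*Smaller heights.* Here $\tau=1$. By Lemma 4.1(b), the function being estimated has bounded derivatives of all orders in $h(z)$ and $h(\zeta)$. Extrapolate it by Lagrange interpolation from the heights $R^{-\varepsilon},2R^{-\varepsilon},\dots,rR^{-\varepsilon}$, in one variable and then in the other. The coefficients are bounded and the error is $O(R^{-r\varepsilon})$. Take $r$ large. ∎

## 6. Proof of Theorem B

It suffices to treat $s=\frac12$ if $\beta<4$, $s\in(\frac12,1)$ if $\beta=4$, and $s=1-\kappa$ if $\beta>4$. Put
$$\omega=(|b|/|\eta|)^{2s-1},\qquad\|g\|_\omega^2=\iint|g|^2\omega .$$
Double integrals are with respect to area, and $\omega\gtrsim1$ on $D'$. By symmetry, every estimate proved for $x\ge0$ also holds for $x\le0$.

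### Step 1: the strip

**Lemma 6.1.** Let $g$ be supported in Σ. Suppose that $\tau=1$, or that $g$ is supported in $\{h\ge\frac12\}$. Then
$$\Big\|\iint g\,Nb\,F_\tau(w)\Big\|_2\lesssim\|g\|_\omega .$$

*Proof.* Let $W_i$ be the contribution of $B_i$, and let $g_i=\|g\|_{L^2(B_i)}$.

*One box.* We claim that $\|W_i\|_2\lesssim g_i$. For $g$ supported in $\{h\ge\frac12\}$ this follows from Lemma 2.1. For $\tau=1$, write $\ell=\ell_i$ and compare $z$ with $u=x_i+i\ell$:
$$N(M-m)(z)=\sum_{|\lambda_k-x_i|\le2\ell}\frac{\xi_k}{z-\lambda_k}+O(T/\ell),$$
where $T$ does not depend on $z\in B_i$ and is bounded in $L^2$. The error contributes $O(g_i)$.

Let $\mathcal C(\lambda)=\iint_{B_i}g(z)/(z-\lambda)$. Young's inequality gives
$$\|\mathcal C\|_{L^4(\mathbb R)}\lesssim\int_0^{C\ell}\eta^{-1/4}\|g1_{B_i}(\cdot+i\eta)\|_{L^2}\,d\eta\lesssim\ell^{1/4}g_i .$$
Hölder's inequality and Lemma 4.1(a) bound the sum over nearby particles by $C\ell^{-1/4}\|\mathcal C\|_{L^4}\lesssim g_i$. This proves the claim. In particular we may discard the boxes $i<K$.

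*The kernel $\mathcal K$.* Summed over all pairs of boxes, it contributes $\kappa N\sum_{k\ge1}|\iint gm^k|^2$. The map $z\mapsto m=re^{i\phi}$ sends Σ into $\{1-r\lesssim1/(N\sin^2\phi)\}$, and $|dz/dm|\asymp|\sin\phi|$. By the radial maximal theorem,
$$N\iint_\Sigma\Big|\sum_k\alpha_km^k\Big|^2\lesssim\sum_k|\alpha_k|^2.$$
By duality the contribution is $\lesssim\sum g_i^2$. The part coming from pairs with $|i-j|<K$ obeys the same bound, because there $N^2q^2|\mathcal K|\lesssim1/(\ell_i|z-\bar\zeta|)$.

*Conclusion.* By Proposition 5.3, for any set of boxes,
$$\mathbb E\Big|\sum_iW_i\Big|^2\lesssim\sum_ig_i^2+\sum_{i>j}R_{ij}^{-2\alpha}g_ig_j .$$
If $\beta<4$, take $\alpha>\frac12$. The kernels $|i-j|^{-2\alpha}$ and $(ij)^{-\alpha}$ are then bounded on $\ell^2$, and the lemma follows.

If $\beta\ge4$, take $\alpha=1-s$ and consider one dyadic range of $i$ at a time. Its second moment is
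$$\lesssim n^{2s-1}\sum g_i^2\lesssim q^{2s-1}\|g\|_\omega^2,$$
because $q/\eta\ge n/q$ on Σ. The square roots of these bounds form a convergent geometric series. ∎

### Step 2: above the strip

Let $D_1=D\cap\{h>1\}$ and $\nu(z)=(\kappa-1)m/b^2$.

**Lemma 6.2.** If $g$ is supported in $D_1$, then $\big\|\iint g\,(X-\nu)\big\|_2\lesssim\|g\|_\omega$.

*Proof.* Apply (3.1) with $\Phi=1/(M-\tilde m)$, and call its right side $U(z)$. Put
$$Z=\log(1-w)=-\int_0^1F_\tau(w)\,d\tau .$$
We have
$$M'\Phi=-Z'+\frac{m+\tilde mw}{b^2},\qquad M\Phi^2=\frac{(m-\tilde mw)(1-w)}{b^2}.$$
Hence
$$X-\nu=U+\mathbb E[Z'\mid\lambda]+q^{-2}\,\mathbb E[O(|Y|)\mid\lambda].$$
The last term is handled by Cauchy–Schwarz, since $\iint_{D_1}q^{-4}h^{-1}\lesssim\sum_{n\text{ dyadic}}n^{-1}\log n\lesssim1$.

*The term $U$.* Let $z,\zeta\in D_1$ have nonnegative real parts, and let $d=z-\bar\zeta$. Primes refer to $\bar\zeta$ and to an independent copy $\xi'$ of the weights. Put
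$$T_{ac}=\sum_j\frac{\xi_j\xi_j'}{(z-\lambda_j)^a(\bar\zeta-\lambda_j)^c},\qquad T=\frac{N(q+q')}{|d|}\gtrsim N .$$
By partial fractions and the first bound of Lemma 2.1, applied with the weights $\xi_j\xi_j'$, we have $\|T_{11}\|_p\lesssim T$. Cauchy's estimate then gives $\|T_{21}\|_p\lesssim T/\eta\le TNq$ and $\|T_{12}\|_p\lesssim TNq'$. Since $|d|\le|z-\lambda|+|\zeta-\lambda|$, we also have
$$\Big\|\sum_j|z-\lambda_j|^{-2}|\zeta-\lambda_j|^{-2}\Big\|_p\lesssim|d|^{-2}\Big(\frac{Nq}\eta+\frac{Nq'}{\operatorname{Im}\zeta}\Big)\lesssim T^2.\tag{6.1}$$
Now insert into (2.3) the formula (3.2) and
$$\partial_iv_j=\mathbb E\Big[\frac{1_{i=j}\Phi\xi_j}{(z-\lambda_j)^2}-\frac{\Phi^2\xi_i\xi_j}{N(z-\lambda_i)^2(z-\lambda_j)}\,\Big|\,\lambda\Big].$$
The integrand is $\Phi\Phi'$ times a linear combination of $NT_{11}$, $T_{11}^2$, $\Phi\Phi'T_{21}T_{12}/N^2$ and diagonal sums. We have $|\Phi|\lesssim1/q$ and $|\Phi|/(N|z-\lambda|)\lesssim1$, so the diagonal sums are controlled by (6.1). Therefore
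$$|\mathbb EU(z)\overline{U(\zeta)}|\lesssim\frac{(q+q')^2}{qq'|d|^2}\lesssim\frac1{|d|^2}+\frac1{qq'|d|},$$
where we used $|q^2-q'^2|\lesssim|d|$. Both kernels are bounded on $L^2(D)$, by Schur's test with the functions $\eta^{-1/2}$ and $q^{-2}$ respectively.

*The term $Z'$.* Choose a cutoff χ equal to 1 on $D_1$, supported in $\{h\ge\frac12,\ \eta\le2\delta(2-|x|)\}$, with $|\nabla\chi|\lesssim1/\eta$. The Cauchy–Pompeiu formula for $\chi Z$ gives
$$\iint gZ'=\iint(\mathfrak Bg)\,\bar\partial\chi\,Z,$$
where $\mathfrak B$ is the Beurling transform. The weight ω is the quotient of the $A_1$ weights $|\eta|^{1-2s}$ and $|b|^{1-2s}$. So it lies in $A_2(\mathbb C)$, and $\|\mathfrak Bg\|_\omega\lesssim\|g\|_\omega$.

Where $\frac12\le h\le1$ we have $|\bar\partial\chi|\lesssim N|b|$, and Lemma 6.1 applies. On the rest of the support of $\bar\partial\chi$ we have $\eta\asymp q^2$. There Cauchy–Schwarz suffices, since $\iint\|Z\|_2^2\,\eta^{-2}\lesssim\sum_{n\text{ dyadic}}1/n\lesssim1$. ∎

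### Step 3: representing the test function

Let $f$ be real and put $F=\sum_kc_km^k$. Then $\operatorname{Re}F$ is the harmonic extension of $f|_{[-2,2]}$ to the slit plane. Dirichlet's principle gives $\sum kc_k^2\lesssim[f]^2$. Also $\sum k^2c_k^2\lesssim\|f'\|_{L^2}^2$, so by interpolation $\sum k^{2s}c_k^2\lesssim\|f\|_{H^s}^2$.

Take $\chi_0$ even in η, equal to 1 for $|\eta|<\frac\delta2(2-|x|)$ and to 0 for $|\eta|\ge\delta(2-|x|)$, with $|\nabla\chi_0|\lesssim q^{-2}$. Put
$$\tilde f=F-i\chi_0\operatorname{Im}F,\qquad g=1_D\,\bar\partial\tilde f .$$
On $D$ we have $\omega\asymp(1-|m|)^{1-2s}$. In the $m$-disc, the support of $\nabla\chi_0$ lies within bounded hyperbolic distance of the real diameter, on which $\operatorname{Im}F=0$. So on that support $|\operatorname{Im}F|^2$ is bounded by the Dirichlet integral of $F$ over a hyperbolic ball of fixed radius. It follows that
$$\|g\|_\omega^2\lesssim\iint_{|m|<1}|\partial_mF|^2(1-|m|)^{1-2s}\asymp\sum_kk^{2s}c_k^2 .$$
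The Cauchy–Pompeiu formula, first for polynomial $f$ and then by approximation, gives almost surely
$$\mathcal N(\tilde f)-N\int f\,d\mu=-\frac2\pi\operatorname{Re}\iint_DgX .$$
Since $X=-\mathbb E[NbY\mid\lambda]$, Lemmas 6.1 and 6.2 control the right side.

It remains to treat $\Delta=f-\tilde f$ on $\mathbb R$. It vanishes on $[-2,2]$, and $\|\Delta\|_{\rm BMO}\lesssim[\Delta]\lesssim[f]$. By John–Nirenberg, the mean of $|\Delta|^4$ over $\pm(2+N^{-2/3}[k-1,k])$ is $\lesssim k^C[f]^4$. By Hölder's inequality, Lemma 4.1(a) and (2.2), the particles in this interval contribute $O(k^{-2}[f])$ to $\|\mathcal N(\Delta)\|_2$.

Altogether,
$$\Big\|\mathcal N(f)-N\int f\,d\mu+\frac2\pi\operatorname{Re}\iint_{D_1}g\nu\Big\|_2\lesssim\begin{cases}[f],&\beta<4,\\ \|f\|_{H^s},&\beta\ge4.\end{cases}\tag{6.2}$$
This proves Theorem B. Note that $\nu=0$ when $\beta=2$. ∎

## 7. The central limit theorems

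### Contiguity

We use Shcherbina's change of variables [Sh]; see also [BFG]. The increasing map $\mathsf T$ that transports μ to $\mu_V$ extends analytically, with $\mathsf T'>0$, to a closed interval $I$ containing $[-2,2]$ in its interior.

Let $\mathbb P_N$ be the GβE conditioned to lie in $I$. Let $\mathbb Q_N$ be the law of $(\mathsf T^{-1}\lambda_j)$ for the $V$-ensemble conditioned to lie in $\mathsf T(I)$. Both conditioning events have probability tending to 1.

Put $\Lambda(x,y)=\log\frac{\mathsf T(x)-\mathsf T(y)}{x-y}$ and $\mathsf F=\sum_j\delta_{x_j}-N\mu$. The two equilibrium conditions show that $V(\mathsf T(x))-x^2/2-2\int\Lambda(x,y)\,d\mu(y)$ is constant on $[-2,2]$. By analyticity it is constant on $I$. Hence $d\mathbb Q_N/d\mathbb P_N=e^{\Psi}/\mathbb E_{\mathbb P_N}e^\Psi$, where
$$\Psi=\frac\beta2\iint\Lambda\,d\mathsf F\,d\mathsf F+\Big(1-\frac\beta2\Big)\int\log\mathsf T'\,d\mathsf F .$$
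For both ensembles, the bound (2.1) holds near the support [BMP, Theorem 1.1, Remark 1.2]. By the Helffer–Sjöstrand formula, $\|\int\varphi\,d\mathsf F\|_2\lesssim\|\varphi\|_{C^r}$ for some fixed $r$. Expanding a smooth periodic extension of Λ in a Fourier series shows that Ψ is tight under both laws.

So $\mathbb E_{\mathbb P_N}e^\Psi$ and its reciprocal $\mathbb E_{\mathbb Q_N}e^{-\Psi}$ are both bounded below. The log-likelihood ratio is therefore tight under both laws, which means that $\mathbb P_N$ and $\mathbb Q_N$ are **mutually contiguous**.

### Proof of Theorem A(1)

Write $f=f_1+f_2$, with $f_1\in C_c^\infty$ and $\|f_2\|_{H^s}$ small. The known CLT applies to $f_1$. A cut-off version of $f_2\circ\mathsf T$ also has small $H^s$ norm.

By (6.2) and contiguity, $\mathcal N(f_2)$ is close in probability to a deterministic constant. The closeness is uniform for large $N$ as $\|f_2\|_{H^s}\to0$. Since σ is continuous on $H^s$, the CLT follows.

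Any such limit theorem can be centred at the median. The other two centrings follow from (6.2). ∎

### Proof of Theorem C

(1) Both $\operatorname{Var}\mathcal N(f_N)$ and $\sigma^2(f_N)$ are $O([f]^2)$, so it suffices to treat a dense class of $f$. The real span of the real and imaginary parts of $x\mapsto(iy-x)^{-1}$, $0<y<\eta_0/2$, is dense, by the identity theorem for analytic functions.

For such $f$, $\mathcal N(f_N)$ is a constant plus a fixed linear combination of the variables $\varepsilon_NX(z)$, where $z=E_N\pm i\varepsilon_Ny$. Integration by parts with the field $(z-\lambda_j)^{-1}$ gives Johansson's loop equation
$$Nb\,\mathbb E[(X-\nu)H]=\mathbb E\Big[\big(X^2+(1-\kappa)X'\big)H+\kappa\sum_j\frac{\partial_jH}{z-\lambda_j}\Big].$$
Take $H=e^{it(\mathcal N(f_N)-\mathbb E\mathcal N(f_N))}$. By (2.1) and Cauchy's estimate, $X^2$ and $X'$ are $O(\varepsilon_N^{-2})$ in $L^1$. For two of our points $z,z_*$, we likewise have in $L^1$
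$$\sum_j\frac1{(z-\lambda_j)(z_*-\lambda_j)^2}=\frac N{b(z_*)}\sum_kk\,m(z)^km(z_*)^k+O(\varepsilon_N^{-3}).$$
The Chebyshev coefficients of $(z-x)^{-1}$ are $2m^k/b$ for $k\ge1$, and $N\varepsilon_N|b|\to\infty$. It follows that
$$\partial_t\mathbb EH=-t\sigma^2(f_N)\,\mathbb EH+o(1),$$
locally uniformly in $t$. This proves (1).

(2) The points $N^{2/3}(\lambda_j-2)$ converge to the Airy$_\beta$ process [RRV], which has a locally bounded intensity by Lemma 4.1(a). By Fatou's lemma and approximation, Theorem B gives $\operatorname{Var}\sum_jf(\mathfrak a_j/L)\lesssim[f]^2$. So we may assume $f\in C_c^\infty$.

Apply (1) with $E_N=2$ and $\varepsilon_N=LN^{-2/3}$, where $N=N(L)$ grows fast enough. The substitution $\phi=\sqrt{\varepsilon_N}\,y$ turns $\sigma^2(f_N)$ into a Riemann sum for the stated integral. ∎

## 8. Failure below the threshold

We prove Theorem A(2). By contiguity it suffices to treat the GβE.

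Let $\mathcal N'$ be an independent copy of $\mathcal N$. Let $\mathcal B$ be the space $C^s$ or $H^{1/2}$ of functions supported in $[-\frac32,\frac32]$. Suppose that every $f\in\mathcal B$ admits a tight centring. The Banach–Steinhaus theorem, for linear maps into the space of random variables with convergence in probability, then gives:
$$\{\mathcal N(f)-\mathcal N'(f):\ N\ge1,\ \|f\|_{\mathcal B}\le1\}\ \text{ is tight.}\tag{8.1}$$
We contradict (8.1).

### The case $\beta=4$, $\mathcal B=H^{1/2}$

Let $f_L(x)=L^{-1/2}\chi(x/L)\cos2\pi x$, with χ a fixed bump. Then $[f_L]\lesssim1$. By scale invariance and bulk convergence, (8.1) implies that the symmetrized statistics of $f_L$ under Sine$_4$ are tight as $L\to\infty$.

The process Sine$_4$ is Pfaffian [M]. One off-diagonal entry of its $2\times2$ kernel is bounded, and the other three entries are $O(1/(1+|r|))$. Its truncated pair correlation is $\cos(2\pi r)/(4|r|)+O(r^{-2})$. So the variance of the statistic is $\asymp\log L$.

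The fourth cumulant is a finite combination of integrals of $\prod_if_L(x_i)^{n_i}$, with $\sum n_i=4$, against traces of cyclic products of the kernel. In such a product the non-decaying entry never occurs twice in a row. Taking absolute values gives $O(\log^2L)$ if it occurs twice, and $O(L^{-1}\log^3L)$ otherwise.

By the Paley–Zygmund inequality, the symmetrized statistic exceeds $c\sqrt{\log L}$ with probability at least $c$. This is a contradiction.

### The case $\beta>4$, $\mathcal B=C^s$ with $s<1-\kappa$

This case suffices, since compactly supported $C^s$ functions lie in $H^{s'}$ for all $s'<s$.

Let $z=x+i\eta$ with $\eta=1/(2N)$, and put $\varphi(z)=N\int_{1+i\eta}^zb$. For $\chi\in C_c^\infty(\frac34,\frac54)$ put
$$A_\chi=N\int\chi(x)e^{-\varphi(z)}(M-m)(z)\,dx,\qquad f_\chi(\lambda)=\int\frac{\chi(x)e^{-\varphi(z)}}{z-\lambda}\,dx .$$
Here $\operatorname{Re}\varphi=O(1)$. All estimates below are uniform over χ bounded in $C^1$.

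**Step 1: $A_\chi=o(N^{1-\kappa})$ in $L^1$.** Proposition 5.3 with $\alpha=\kappa$ gives $\|A_\chi\|_2\lesssim N^{1-\kappa}$.

We have $|f_\chi|\lesssim\log N$ and $|f_\chi'|\lesssim N$. So $f_\chi$ is the sum of a function of $\mathcal B$-norm $O(N^s\log N)$ and a function of bounded $H^1$ norm. Moreover, $A_\chi$ differs from $\mathcal N(f_\chi)$ by a constant plus $O(\sqrt N\log N)$ in $L^2$.

By (8.1), Theorem B and uniform integrability, $A_\chi-\mathbb EA_\chi=o(N^{1-\kappa})$ in $L^{3/2}$.

The variable $\sum_j\lambda_j$ is a centred Gaussian of variance κ. Integrating by parts, first along $(1,\dots,1)$ and then in $x$, gives
$$\mathbb E\Big[A_{\chi/b}\sum_j\lambda_j\Big]=-\kappa\,\mathbb EA_\chi+O(1).$$
The left side is $o(N^{1-\kappa})$, so $\mathbb EA_\chi=o(N^{1-\kappa})$ as well.

**Step 2: the amplitude $\mathsf B$ vanishes.** Fix $n_2\ge K_0$, and let $\zeta=x_2+i\eta$ be the point near the right edge with $n(\zeta)=n_2$. Use the path of §5 ending at $\frac34+i\eta$. On the support of χ we have $R\asymp(Nn_2)^{1/2}$. By (5.7) and Lemma 5.2(c),(d),
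$$\mathbb E[A_\chi\overline{w(\zeta)}]=-N\mathsf B\int\chi\,b\,e^{-\varphi}\mathcal E\,dx+o(N^{1-\kappa}).$$
The function $be^{-\varphi}\mathcal E$ has modulus $\asymp(Nn_2)^{-\kappa}$ and bounded logarithmic derivative. Take $\chi\ge0$ with small support, so that there is no cancellation in the integral. As $w(\zeta)$ is bounded, Step 1 forces $\mathsf B\to0$ as $N\to\infty$, for each fixed $n_2$.

**Step 3: the amplitude cannot vanish.** Let $n_2\to\infty$, with $N$ growing so fast that $\mathsf B\to0$ and $q_2\to0$. Put $z(r)=\zeta+r/(Nq_2)$, and consider the bounded positive semidefinite kernels
$$H_k(r,r')=\mathbb E\big[w(z(r))^k\,\overline{w(z(r'))}^k\big].$$
In this limit the mixed operator in (3.3), with its sign, becomes $\kappa d^{-1}(1-ww_2)^2\partial_w\partial_{w_2}$. The terms of size $q^{-2}$ disappear. So along a subsequence the kernels converge off the diagonal, and the limits satisfy
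$$\partial_rH_k=ikH_k+\frac{\kappa k^2}{r-r'}(H_{k-1}-2H_k+H_{k+1}),\qquad H_0=1 .$$
By Hermitian symmetry $(\partial_r+\partial_{r'})H_k=0$. Thus $H_k$ is a bounded positive definite function of $r-r'$.

Since $\mathsf B\to0$, Lemma 5.2(d) gives $H_1(r)=O(|r|^{-2\kappa-c})$. So $\psi(r)=r^{2\kappa}e^{-ir}H_1(r)$ tends to zero both as $r\downarrow0$ and as $r\to\infty$. Hence
$$\int_0^\infty e^{-\varepsilon r}\psi'(r)\,dr\to0\qquad(\varepsilon\downarrow0).\tag{8.2}$$

On the other hand, the equation for $H_1$ says that
$$\psi'=\kappa r^{2\kappa-1}e^{-ir}(1+H_2).$$
Because $2\kappa<1$, the function $e^{-\varepsilon|r|}|r|^{2\kappa-1}$ has a positive Fourier transform. Since $H_2$ is positive definite, its contribution to (8.2) has nonnegative real part. Therefore
$$\operatorname{Re}\int_0^\infty e^{-\varepsilon r}\psi'(r)\,dr\ \ge\ \kappa\Gamma(2\kappa)\operatorname{Re}(\varepsilon+i)^{-2\kappa}\ \longrightarrow\ \kappa\Gamma(2\kappa)\cos\pi\kappa>0 .$$
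This contradicts (8.2) and proves Theorem A(2). ∎
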